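\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Uh}{\mathcal{U}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ab}{\mathrm{ab}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{rem}{Remark}
\newenvironment{example}{\par\medskip\noindent{\bf Example.}}{\par\medskip}

\begin{document}
\title{Higher order mixing for algebraic actions of polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
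Let a countable group $\Gamma$ act by automorphisms on a compact metrizable abelian group $X$ with Haar probability measure $\nu$. This algebraic action is \textit{mixing of order $r$} if for all Borel sets $B_1,\ldots,B_r$ we have
\begin{equation}\label{eq:mix}
\nu(\gamma_1B_1\cap\ldots\cap\gamma_rB_r)\longrightarrow\nu(B_1)\cdots\nu(B_r)
\end{equation}
as $\gamma_i^{-1}\gamma_j\to\infty$ for all $i\neq j$. For $r=2$ one simply says mixing. For $\Gamma=\Z^N$ and connected $X$, a theorem of Schmidt and Ward \cite{SW} asserts that mixing implies mixing of all orders.

We determine the connected algebraic actions which are mixing of all orders for every polycyclic-by-finite group $\Gamma$. Put $\T=\mathbb{R}/\Z$. If $C\subset\Gamma$ is infinite cyclic, the shift on $\T^{\Gamma/C}$ is not mixing. Our main result, Theorem \ref{main}, says that these shifts account for all failures of \eqref{eq:mix}:
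\begin{quote}
\it A connected $X$ is mixing of all orders if and only if it has no non-trivial algebraic factor in common with a closed invariant subgroup of any $\T^{\Gamma/C}$.
\end{quote}
Equivalently, the injective hull of the dual module $M=X^*$ defines a mixing action.

For virtually nilpotent $\Gamma$ we prove more. An algebraic action, connected or not, is mixing of all orders as soon as its restrictions to all abelian subgroups are. In particular, \textit{the Schmidt--Ward theorem holds for all finitely generated virtually nilpotent groups.} Another consequence concerns Ledrappier's rule \cite{Le}. Over $\Z^2$ it defines the standard example of a mixing action which is not mixing of order three. Over the Heisenberg group it defines a subshift of entropy zero which is mixing of all orders. On the other hand, the Schmidt--Ward theorem is false for $\Z^2\rtimes\Z$ with hyperbolic action, so that the injective hull is needed in general.

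Our starting point was Deninger's paper \cite{D}, where dynamical invariants of $X$ are expressed through the $\Z\Gamma$-module $M$. Its explicit results for general modules use prime filtrations and are therefore confined to $\Gamma=\Z^N$. The theory of higher order mixing in \cite{SW}, \cite[\S\,27]{Sch} and \cite{Ma} depends on commutative algebra in the same way, and it is for mixing that we remove this restriction. We do not study the $p$-adic limits of \cite{D}. We do show that for principal actions, $p$-adic expansiveness in the sense of \cite{D} excludes the above obstruction.

For non-commutative groups acting on tori, higher order mixing was studied in \cite{Bh} and \cite{BG}. Actions of amenable groups with completely positive entropy are mixing of all orders by \cite{RW}, but this says nothing about actions of entropy zero. To our knowledge the analogue of the Schmidt--Ward theorem was not known even for the Heisenberg group, whose algebraic actions are surveyed in \cite{LS}.

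The only Diophantine input in our proofs is the theorem of \cite{SW} itself. From the theory of polycyclic group rings we take the classical arguments with elements of minimal support and the generic freeness theorem of Hall and Roseblade \cite{H}, \cite{R}. Injective hulls of induced modules were studied by Brookes and Brown \cite{BB}, and \S\,\ref{sec:ess} is close in spirit to their work. The main step is to turn a failure of \eqref{eq:mix} into a connection on a localization of $M$. That a connection compatible with difference operators forces a very special structure is familiar from the theory of difference equations, cf.\ \cite{SS}.

In \S\,\ref{sec:rel} we encode the failures of \eqref{eq:mix} in a module $J_\Gamma(M)$ over an ultrapower of $\Gamma$. Nilpotent groups are treated in \S\,\ref{sec:nil}. In \S\,\ref{sec:ess} we show that in characteristic zero the vanishing of $J_\Gamma$ passes to essential extensions. In \S\,\ref{sec:conn} we construct the connection and prove the vanishing theorem. The dynamical consequences are drawn in \S\,\ref{sec:dyn}, and \S\,\ref{sec:princ} contains examples of principal actions.

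\section{Asymptotic relations in modules}\label{sec:rel}
All modules are left modules. Group rings and crossed products of polycyclic-by-finite groups over Noetherian rings are Noetherian. We refer to \cite{MR} for this and other standard ring theory, and to \cite{Se} for polycyclic groups. A submodule is \textit{essential} if it meets every non-zero submodule non-trivially. A non-zero module is \textit{uniform} if all its non-zero submodules are essential. For $H\subset G$ and an $H$-module $L$ we write
\[
\Ind_H^GL=\bigoplus_{g\in G/H}gL\;.
\]
We call a $\Gamma$-module \textit{mixing} if each non-zero element has a finite stabilizer.

Fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$. The words ``almost all $n$'' refer to $\omega$, and $Y^\omega\supset Y$ denotes the ultrapower of a set $Y$. For a $\Gamma$-module $M$ we define the $\Gamma^\omega$-module of \textit{asymptotic relations}
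\[
J_\Gamma(M)=\ker\big(\Ind_\Gamma^{\Gamma^\omega}M\longrightarrow M^\omega\big)\;,
\]
where $g\otimes m$ is mapped to $(g_nm)$ for $g=(g_n)$.

\begin{prop}\label{dict}
An algebraic action on $X$ is mixing if and only if $M=X^*$ is mixing. It is mixing of all orders if and only if $J_\Gamma(M)=0$.
\end{prop}

\begin{proof}
In \eqref{eq:mix} we may replace indicator functions by characters. Thus mixing of order $r$ fails if and only if there are $m_1,\ldots,m_r\in M$, not all zero, and sequences $\gamma_{i,n}$ with
\[
\sum_i\gamma_{i,n}m_i=0\quad\text{and}\quad\gamma_{i,n}^{-1}\gamma_{j,n}\to\infty\ \text{ for } i\neq j\;.
\]
For $r=2$ this gives the first claim. In general the elements $\gamma_i=(\gamma_{i,n})$ lie in distinct cosets of $\Gamma$, so $\sum\gamma_i\otimes m_i$ is a non-zero element of $J_\Gamma(M)$. Conversely, consider such an element and a finite set $S\subset\Gamma$. For almost all $n$ the relation holds and $\gamma_{i,n}^{-1}\gamma_{j,n}\notin S$ for $i\ne j$. Letting $S$ grow we obtain the required sequences.
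\end{proof}

The result of \cite{SW} therefore reads as follows.

\begin{theorem}[Schmidt--Ward]\label{SW}
If $M$ is a mixing $\Z^N$-module without $\Z$-torsion, then $J_{\Z^N}(M)=0$.
\end{theorem}

\begin{lemma}\label{basic}
Let $M$ be a $\Gamma$-module and $H\subset\Gamma$ a subgroup.\\
a) For a submodule $M'$ we have $J_\Gamma(M')=J_\Gamma(M)\cap\Ind_\Gamma^{\Gamma^\omega}M'$. The functor $J_\Gamma$ commutes with direct sums and directed unions.\\
b) $J_H(M)=J_\Gamma(M)\cap\bigoplus_{g\in H^\omega\Gamma/\Gamma}gM$. If $H$ has finite index, then $J_H(M)=J_\Gamma(M)$.\\
c) If $L$ is an $H$-module with $J_H(L)=0$, then $J_\Gamma(\Ind_H^\Gamma L)=0$.\\
d) If $J_\Gamma(M)=0$, then $M$ is mixing.
\end{lemma}

\begin{proof}
Part a) is clear. Part b) holds because $H^\omega\cap\Gamma=H$, and because $H^\omega\Gamma=\Gamma^\omega$ if the index is finite. In c) the map in question is the composition
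\[
\Ind_{H^\omega}^{\Gamma^\omega}\Ind_H^{H^\omega}L\longrightarrow\Ind_{H^\omega}^{\Gamma^\omega}L^\omega\longrightarrow(\Ind_H^\Gamma L)^\omega\;.
\]
The first arrow is injective by assumption. The second is injective because $gH^\omega\neq g'H^\omega$ implies $g_nH\neq g_n'H$ for almost all $n$. For d), if pairwise distinct elements $g_n$ fix $m\neq0$, then $g\otimes m-1\otimes m$ is a non-zero element of $J_\Gamma(M)$.
\end{proof}

\begin{lemma}\label{supp}
Over any ring, a non-zero submodule $U$ of a direct sum $\bigoplus Y_i$ contains a non-zero submodule which lies in a finite partial sum and projects injectively to each summand of that partial sum.
\end{lemma}

\begin{proof}
Take the submodule generated by a non-zero element of $U$ with the least number of non-zero components.
\end{proof}

\section{Nilpotent groups}\label{sec:nil}
An ultrapower of a nilpotent group is nilpotent, so all its subgroups are subnormal. We exploit this as follows.

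\begin{lemma}\label{subn}
Let $H$ be a subnormal subgroup of $G$ and $L$ an $H$-module.\\
a) If $L_0\subset L$ is essential, then so is $\Ind_H^GL_0\subset\Ind_H^GL$.\\
b) Suppose that $\Ind_H^GL$ has a non-zero $G$-submodule $U$ with $U\cap L=0$. Then some non-zero $H$-submodule of $L$ embeds into $\bigoplus_{gH\neq H}gL$.
\end{lemma}

\begin{proof}
a) We may assume that $H$ is normal. Then the inclusion is a direct sum of essential inclusions $gL_0\subset gL$ of $H$-modules.

b) We use induction on the length of a subnormal chain, the case $H=G$ being vacuous. Let $G'$ be the last proper term of the chain and put $L'=\Ind_H^{G'}L$. Apply Lemma \ref{supp} to the $G'$-module $\bigoplus_{g\in G/G'}gL'$ and translate by an element of $G$. We obtain a non-zero $G'$-submodule
\[
U_0\subset U\cap(L'\oplus g_2L'\oplus\ldots\oplus g_sL')
\]
which projects injectively to each summand. Let $U_1$ be its image in $L'$. If $U_1\cap L=0$, the induction hypothesis applies to $U_1$. Otherwise $s\geq2$ since $U\cap L=0$, and $U_1\cap L$ embeds into $g_2L'$.
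\end{proof}

\begin{theorem}\label{nil}
Let $\Gamma$ be finitely generated and virtually nilpotent, and let $M$ be a $\Z\Gamma$-module. If $J_A(M)=0$ for every abelian subgroup $A$, then $J_\Gamma(M)=0$.
\end{theorem}

\begin{proof}
By Lemma \ref{basic} we may assume that $\Gamma$ is torsion-free nilpotent and that $M$ is finitely generated. By induction on the Hirsch length, $J_N(M)=0$ for all subgroups $N$ of infinite index. By Lemmas \ref{basic} a) and \ref{subn} a), it suffices to show that $J_\Gamma$ vanishes on some essential submodule of $M$. Since some finite direct sum of uniform submodules is essential, we may assume that $M$ is uniform.

Suppose that $J_\Gamma(M)\neq0$. Let $Z$ be the centre of $\Gamma$, and put $H=\Gamma Z^\omega$ and $L=\Ind_\Gamma^HM$. Then $J_\Gamma(M)\cap L=J_Z(M)=0$. By Lemma \ref{subn} b), a non-zero submodule of $L$ embeds into
\[
Y=\bigoplus_{g\in\Omega}gM\;,\qquad\Omega=(\Gamma^\omega\smallsetminus H)/\Gamma\;.
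\]
As a $\Gamma$-module, $L$ is a direct sum of copies of $M$. By Lemma \ref{supp}, a non-zero submodule $M_1$ of $M$ therefore embeds into $Y$.

The group $\Gamma$ has no finite orbit on $\Omega$. Indeed, suppose that $g^{-1}\Gamma_0g\subset\Gamma$ for a subgroup $\Gamma_0$ of finite index. For almost all $n$ we have $g^{-1}\gamma g=g_n^{-1}\gamma g_n$ for the finitely many generators $\gamma$ of $\Gamma_0$. For such an $n$ the element $gg_n^{-1}$ centralizes $\Gamma_0$. Roots in $\Gamma$ are unique, so the centralizer of $\Gamma_0$ in $\Gamma$ is $Z$. Hence $gg_n^{-1}\in Z^\omega$ and $g\in H$.

Thus $Y$ is a direct sum of $\Gamma$-modules induced from subgroups of infinite index. After shrinking $M_1$ it embeds into one of them, by Lemma \ref{supp}. A subgroup of infinite index in $\Gamma$ lies in a normal subgroup $N$ with $\Gamma=N\rtimes\langle t\rangle$ and $t$ of infinite order. Hence $M_1\subset\bigoplus_{j\in\Z}t^jL'$ for some $N$-module $L'$.

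Choose a non-zero $N$-submodule $V\subset M_1$ as in Lemma \ref{supp}. Looking at components of highest degree, we see that the sum $\sum_jt^jV$ is direct. So $M$ contains $\Ind_N^\Gamma V$, and this submodule is essential. Since $J_N(V)\subset J_N(M)=0$, Lemma \ref{basic} c) gives $J_\Gamma(\Ind_N^\Gamma V)=0$. Therefore $J_\Gamma(M)=0$, a contradiction.
\end{proof}

\section{Essential extensions}\label{sec:ess}
In general a polycyclic group is not subnormal in its ultrapower. In this section we prove a substitute for Lemma \ref{subn} a) in characteristic zero.

Let $F$ denote the Fitting subgroup of a polycyclic group $\Gamma$, i.e.\ its largest nilpotent normal subgroup. We call $\Gamma$ \textit{neat} if it is torsion-free and $\Gamma/F$ is free abelian. By Mal'cev's theorem every polycyclic-by-finite group has a neat normal subgroup of finite index. For neat $\Gamma$ the subgroup $\Gamma F^\omega$ is normal in $\Gamma^\omega$.

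\begin{lemma}\label{retract}
Let $\Gamma$ be neat and let $G$ be a finitely generated group with $\Gamma\subset G\subset\Gamma F^\omega$.\\
a) $G$ is polycyclic, and $G=P\rtimes\Gamma$ for a subgroup $P\subset F^\omega$.\\
b) Suppose that $\tau\Gamma\tau^{-1}\subset G$ for some $\tau\in\Gamma^\omega$. After changing $\tau$ within its coset $\tau\Gamma$, we can choose $P$ such that $\tau\gamma\tau^{-1}\in P\gamma$ for all $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Let $Z_i$ be the upper central series of $F$ and put $G_i=G\cap Z_i^\omega$. For large $i$ we have $G/G_i=\Gamma/F$. Suppose that $G/G_i$ is polycyclic, hence finitely presented. Then $G_i/G_{i-1}$ is a finitely generated $G$-submodule of $(Z_i/Z_{i-1})^\omega\cong(\Z^d)^\omega$. Here $G$ acts through $\GL_d(\Z)$, so this submodule is a finitely generated abelian group. By descending induction $G$ is polycyclic.

In particular $G$ is finitely presented. Its inclusion into $\Gamma^\omega$ is therefore given by homomorphisms $\rho_n:G\to\Gamma$, defined for almost all $n$. All subgroups of $G$ are finitely generated. Hence for almost all $n$ the map $\rho_n$ is the identity on $\Gamma$, sends $G\cap F^\omega$ into $F$, and in case b) sends $\tau\gamma\tau^{-1}$ to $\tau_n\gamma\tau_n^{-1}$ for all $\gamma$. Fix such an $n$, put $P=\ker\rho_n$, and replace $\tau$ by $\tau\tau_n^{-1}$. Since $G=\Gamma(G\cap F^\omega)$, we have $P\subset F^\omega$.
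\end{proof}

A non-trivial normal subgroup $A$ of a polycyclic group $G$ will be called \textit{scalar} if there are an injective homomorphism $\iota:A\to(\oQ,+)$ and a character $\mu:G\to\oQ^\times$ with
\[
\iota(gag^{-1})=\mu(g)\,\iota(a)\;.
\]
The values of $\mu$ are then units in a number field. A free abelian normal subgroup $A$ is scalar if $G$ acts irreducibly on $A\otimes\Q$ through an abelian quotient.

We need the following generic freeness theorem \cite{H}, \cite{R}.

\begin{theorem}[Hall, Roseblade]\label{HR}
Let $k$ be a field, $A$ a free abelian normal subgroup of a polycyclic group $G$, and $Y$ a finitely generated $kG$-module. There is an element $0\neq r\in kA$ such that, after inverting all $G$-conjugates of $r$, the module $Y$ becomes free over the resulting localization of $kA$.
\end{theorem}

We also need a version of Maschke's theorem \cite{P}, whose proof we recall.

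\begin{lemma}\label{maschke}
Let $k$ have characteristic zero and let $\Gamma_0$ be normal of finite index in $\Gamma$. An essential inclusion $M_0\subset M$ of $k\Gamma$-modules is essential over $k\Gamma_0$.
\end{lemma}

\begin{proof}
Choose a $k\Gamma_0$-submodule $W$ such that $M_0\oplus W$ is essential over $k\Gamma_0$. The $k\Gamma$-module $M'=\bigcap_\gamma\gamma(M_0\oplus W)$ is still essential over $k\Gamma_0$. It contains $M_0$ as a direct summand over $k\Gamma_0$, and by averaging also over $k\Gamma$. Hence $M'=M_0$.
\end{proof}

\begin{prop}\label{semidirect}
Let $G=P\rtimes\Gamma$ be polycyclic, where $P$ lies in a nilpotent normal subgroup $N$ with $G/N$ abelian. Let $k$ be a field of characteristic zero and $M_0\subset M$ an essential inclusion of finitely generated $k\Gamma$-modules. Then $\Ind_\Gamma^GM_0\subset\Ind_\Gamma^GM$ is essential.
\end{prop}

\begin{proof}
We use induction on the Hirsch length of $P$. If $P$ is finite, let $\Gamma_0$ be its centralizer in $\Gamma$. Over $k\Gamma_0$ the inclusion is a direct sum of copies of $M_0\subset M$, and Lemma \ref{maschke} applies.

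If $P$ is infinite, it meets the centre of the finitely generated nilpotent group $N$ in an infinite subgroup. Hence $P$ contains a scalar normal subgroup $A$ of $G$. Suppose that a non-zero submodule $U\subset\Ind_\Gamma^GM$ meets $\Ind_\Gamma^GM_0$ trivially. Then we have an exact sequence
\begin{equation}\label{eq:UQ}
0\longrightarrow U\longrightarrow\Ind_\Gamma^G(M/M_0)\longrightarrow Q\longrightarrow0\;.
\end{equation}
Choose $r\in kA$ as in Theorem \ref{HR} for both $U$ and $Q$. Let $k_0$ be the field generated by the coefficients of $r$.

We may assume that $\iota(A)$ and $\mu(G)$ lie in the ring of integers of a number field. Let $\mathfrak p$ be a prime of degree one of this ring, lying over a large prime number $\ell$, and put $A_0=\iota^{-1}(\mathfrak p)$. Then $A_0$ is normal in $G$ and has index $\ell$ in $A$. The support of $r$ has fewer than $\ell$ elements and injects into $A/A_0$. Moreover the $\ell$-th cyclotomic polynomial is irreducible over the finitely generated field $k_0$. Consider the central idempotent
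\[
e=1-\ell^{-1}\sum_{a\in A/A_0}a\quad\text{of}\quad k[G/A_0]
\]
and put $\Lambda=e\,k[A/A_0]$. The image of $r$ is a non-zero element of the field $e\,k_0[A/A_0]$. Thus $r$ and all its conjugates are invertible in $\Lambda$.

After localization $Q$ is free, so \eqref{eq:UQ} stays exact under $\Lambda\otimes_{kA}-$. The localization of $U$ is free as well, and it is non-zero because $\Ind_\Gamma^GM$ is $kA$-free. Hence $\Lambda\otimes_{kA}U\neq0$. Its image in
\[
\Lambda\otimes_{kA}\Ind_\Gamma^GM=e\,\Ind_\Gamma^{G/A_0}M
\]
is therefore a non-zero submodule which meets $\Ind_\Gamma^{G/A_0}M_0$ trivially. This contradicts the induction hypothesis for $G/A_0=(P/A_0)\rtimes\Gamma$.
\end{proof}

\begin{theorem}\label{ess}
Let $\Gamma$ be polycyclic-by-finite, $k$ a field of characteristic zero, and $M_0\subset M$ an essential inclusion of $k\Gamma$-modules. If $J_\Gamma(M_0)=0$, then $J_\Gamma(M)=0$.
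\end{theorem}

\begin{proof}
By Lemmas \ref{basic} b) and \ref{maschke} we may assume that $\Gamma$ is neat. Any element of $\Ind_\Gamma^{\Gamma F^\omega}M$ lies in $\Ind_\Gamma^GM'$ for some $G$ as in Lemma \ref{retract} and some finitely generated $M'\subset M$. Apply Proposition \ref{semidirect} to $M'\cap M_0\subset M'$, with $N=G\cap F^\omega$. It follows that the inclusion $M_0\subset M$ remains essential after induction to $\Gamma F^\omega$. This group is normal in $\Gamma^\omega$, so as in Lemma \ref{subn} a) the inclusion remains essential after induction to $\Gamma^\omega$. Now use Lemma \ref{basic} a).
\end{proof}

\section{A formal connection}\label{sec:conn}
In this section $k=\oQ$. The twist of a module $Y$ by a character $\psi$ with values in $k^\times$ is denoted by $Y(\psi)$. By a \textit{partial map} from $Y$ to $Y'$ we mean a non-zero homomorphism from a submodule of $Y$ to $Y'$.

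Let $A$ be a scalar normal subgroup of a polycyclic group $G$, with $\iota$ and $\mu$ as above. Let $K\supset k$ be a field, and let $g\in G$ act on $\Oh=K[[\xi]]$ by $\xi\mapsto\mu(g)\xi$. The ring homomorphism
\[
KA\longrightarrow\Oh\;,\qquad a\longmapsto\exp(\iota(a)\xi)
\]
is injective and $G$-equivariant. For a $KG$-module $Y$ put $Y_\Oh=\Oh\otimes_{KA}Y$. This is a module over the Noetherian crossed product $R=\Oh\otimes_{KA}KG$ of $\Oh$ by $G/A$. The quotient $Y_\Oh/\xi Y_\Oh$ is the module of coinvariants $Y_A$.

\begin{lemma}\label{lead}
Let $Y,Y'$ be finitely generated $KG$-modules which are free over $KA$, and suppose that there is a partial map from $Y$ to $Y'$. Then there are an integer $j$, an $R$-submodule $\Uh\subset Y_\Oh$ with $\Uh\cap\xi Y_\Oh=\xi\Uh$, and an $R$-linear map
\[
\theta:\Uh\longrightarrow Y'(\mu^j)_\Oh
\]
which is non-zero modulo $\xi$. In particular there is a partial map from $Y_A$ to $Y'_A(\mu^j)$.
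\end{lemma}

\begin{proof}
Let $\varphi:U\to Y'$ be the partial map. The field $K((\xi))$ is flat over $KA$, and $\varphi$ stays non-zero after this base change since $Y'$ is $KA$-free. Put
\[
\Uh=\big(K((\xi))\otimes_{KA}U\big)\cap Y_\Oh\;.
\]
This is a finitely generated $R$-module on which $\varphi$ is non-zero. Since $Y'_\Oh$ is $\Oh$-free, there is a largest $j\in\Z$ with $\varphi(\Uh)\subset\xi^jY'_\Oh$. Take $\theta=\xi^{-j}\varphi$.
\end{proof}

Now let $\Gamma$ be neat and let $E$ be an indecomposable injective $k\Gamma$-module. Then $E$ is uniform. It contains a finitely generated critical submodule $M_0$, cf.\ \cite[\S\,6.2]{MR}. Thus all non-zero submodules of $M_0$ have the same Krull dimension $\alpha$, and all proper quotients have smaller Krull dimension.

Call a $k\Gamma$-module \textit{small} if all its finitely generated submodules have Krull dimension less than $\alpha$. Smallness is preserved by subquotients, extensions, sums and twists. The module $E$ has no non-zero small submodule. Let $V\subset E$ be the preimage of the largest small submodule of $E/M_0$.

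\begin{lemma}\label{V}
a) Every proper quotient of $V$ is small.\\
b) For small $S$ and every character $\psi$ we have
\[
\Hom_{k\Gamma}(S,V(\psi))=\Ext^1_{k\Gamma}(S,V(\psi))=0\;.
\]
c) Every non-zero $k\Gamma$-homomorphism $V\to V(\psi)$ is an isomorphism.
\end{lemma}

\begin{proof}
Part a) holds because every non-zero submodule of $V$ meets $M_0$. In b) we may take $\psi=1$. The claim then follows since $E$ is injective and neither $E$ nor $E/V$ has a non-zero small submodule. In c) the map is injective, for otherwise its image would be small. Its cokernel is small by a). By b) this cokernel splits off and hence vanishes.
\end{proof}

By c) the ring $\End_{k\Gamma}(V)$ is a division algebra over $k$. We fix a maximal subfield $K\supset k$. It is its own centralizer, so $V$ is a $K\Gamma$-module with
\begin{equation}\label{eq:schur}
\End_{K\Gamma}(V)=K\;.
\end{equation}
For a character $\lambda$, a \textit{$\lambda$-cocycle} is a function $\beta$ with $\beta(gh)=\beta(g)+\lambda(g)\beta(h)$.

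\begin{prop}\label{theta}
Assume that $J_F(E)=0$ and $J_\Gamma(E)\neq0$. Then there are a character $\lambda:\Gamma/F\to k^\times$ of infinite order, a $\lambda$-cocycle $\beta:\Gamma\to k$ with $\beta|_F\neq0$, and a series
\[
\theta(\xi)=1+\theta_1\xi+\theta_2\xi^2+\ldots\;\in\End_K(V)[[\xi]]
\]
with the following properties.\\
a) For all $\gamma\in\Gamma$ we have
\begin{equation}\label{eq:theta}
\gamma^{-1}\theta(\xi)\gamma=\exp(-\beta(\gamma)\xi)\,\theta(\lambda(\gamma)\xi)\;.
\end{equation}
b) There are a finite dimensional $K$-subspace $W\subset V$ and a series $0\neq u\in W[[\xi]]$ with $\theta(\xi)u\in W[[\xi]]$.
\end{prop}

\begin{proof}
\textit{Step 1: a partial map.} The $K\Gamma$-module $M=KM_0\subset V$ is finitely generated, and $J_\Gamma(M)\neq0$ by Theorem \ref{ess}. Put $H=\Gamma F^\omega$ and $L=\Ind_\Gamma^HM$. Then $H$ is normal in $\Gamma^\omega$, and $J_\Gamma(M)\cap L=J_F(M)=0$. Apply Lemma \ref{supp} over $KH$ and translate. We find $\tau\notin H$ and a non-zero $KH$-module which embeds into both
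\[
L=\Ind_\Gamma^HM\quad\text{and}\quad\tau L=\Ind_{\Gamma'}^H\tau M\;,\qquad\Gamma'=\tau\Gamma\tau^{-1}\;.
\]
The two images of a non-zero element involve only finitely many cosets. Hence, for some finitely generated $G\subset H$ containing $\Gamma$ and $\Gamma'$, there is a partial map of $KG$-modules
\begin{equation}\label{eq:partial}
\text{from}\quad\Ind_\Gamma^GM\quad\text{to}\quad\Ind_{\Gamma'}^G\tau M\;.
\end{equation}
Changing $\tau$ within $\tau\Gamma$ affects neither $\Gamma'$ nor $\tau M$. By Lemma \ref{retract} we may thus assume that
\[
G=P\rtimes\Gamma=P\rtimes\Gamma'\;,\qquad P\subset F^\omega\;,\qquad\tau\gamma\tau^{-1}=a(\gamma)\gamma\ \text{ with } a(\gamma)\in P\;.
\]

\textit{Step 2: the cocycle.} Let $\lambda_1,\ldots,\lambda_s$ be the eigencharacters of the abelian group $\Gamma/F$ on $F^{\ab}\otimes k$. If they are all trivial on $\gamma$, then $\gamma$ acts unipotently on the Mal'cev Lie algebra of $F$. The normal subgroup $F\langle\gamma\rangle$ is then nilpotent, so $\gamma\in F$. Thus the $\lambda_i$ separate the elements of $\Gamma/F$. Since $\tau\notin\Gamma F^\omega$, one of them, which we call $\lambda$, satisfies
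\[
\lambda(\tau)\in k^\omega\smallsetminus k\;.
\]
In particular $\lambda$ has infinite order.

Choose a non-zero homomorphism $b:F\to k$ with $b(\gamma f\gamma^{-1})=\lambda(\gamma)b(f)$. The cohomology of the abelian group $\Gamma/F$ with coefficients in the non-trivial character $\lambda$ vanishes. By the inflation-restriction sequence, $b$ therefore extends to a $\lambda$-cocycle on $\Gamma$. This induces a map $b:\Gamma^\omega\to k^\omega$.

Choose a $k$-linear form $l:k^\omega\to k$ with $l(1)=0$ and $l(\lambda(\tau))=1$. On $G$ the character $\lambda$ takes its values in $k^\times$, so $c=l\circ b$ is a $\lambda$-cocycle on $G$. It vanishes on $\Gamma$. Put
\[
\beta(\gamma)=c(\tau\gamma\tau^{-1})=c(a(\gamma))\;.
\]
This is a $\lambda$-cocycle on $\Gamma$. For $f\in F$ we have $b(\tau f\tau^{-1})=\lambda(\tau)b(f)$, whence $\beta|_F=b|_F\neq0$.

\textit{Step 3: reduction to one variable.} On $P$ the map $c$ is a non-zero homomorphism with $c(gxg^{-1})=\lambda(g)c(x)$. Let $P_0$ be its kernel. Then
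\[
\overline G:=G/P_0=A\rtimes\Gamma\;,
\]
where $A=P/P_0$ is scalar with $\iota=c$ and $\mu=\lambda$.

Intersect $P_0$ with the groups $Z_i^\omega$ from the proof of Lemma \ref{retract}. The factors are free abelian and $G$ acts on them through $\Gamma/F$. After refining, we obtain a $G$-invariant series of $P_0$ with scalar factors. Now apply the last assertion of Lemma \ref{lead} to \eqref{eq:partial}, once for each factor. This is possible because $P$ meets $\Gamma$ and $\Gamma'$ trivially: at each stage the modules are free over the factor, and their coinvariants are the corresponding induced modules of the quotient group. We obtain a partial map from $\Ind_\Gamma^{\overline G}M$ to a twist of $\Ind_{\Gamma'}^{\overline G}\tau M$.

Apply Lemma \ref{lead} once more, now to $A$. Identify $\tau M$ with $M$, so that $\tau\gamma\tau^{-1}$ acts as $\gamma$. For some character $\psi$ we get a submodule $\Uh\subset\Oh\otimes_KM$ with $\Uh\cap\xi(\Oh\otimes_KM)=\xi\Uh$, and an $\Oh$-linear $\Gamma$-map
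\[
\theta:\Uh\longrightarrow\Oh\otimes_KM(\psi)
\]
which is non-zero modulo $\xi$. On the source, $\gamma$ sends $h(\xi)\otimes m$ to $h(\lambda(\gamma)\xi)\otimes\gamma m$. On the target there is the additional factor $\exp(-\beta(\gamma)\xi)$, because $\gamma=a(\gamma)^{-1}\cdot\tau\gamma\tau^{-1}$.

\textit{Step 4: extension to $V$.} Put $\Oh_n=\Oh/\xi^n$. The module $\Uh/\xi^n\Uh$ embeds into $\Oh_n\otimes_KV$. The cokernel is filtered by twists of $V/(\Uh/\xi\Uh)$, so it is small by Lemma \ref{V} a). The module $\Oh_n\otimes_KV(\psi)$, with the action of the target, is filtered by twists of $V$. By Lemma \ref{V} b), the reduction of $\theta$ has a unique $k\Gamma$-linear extension
\[
\Oh_n\otimes_KV\longrightarrow\Oh_n\otimes_KV(\psi)\;.
\]
Its commutator with $\xi$, or with an element of $K$, is a homomorphism into a twist of the target which vanishes on $\Uh/\xi^n\Uh$. Hence it is zero, and the extension is $\Oh$-linear. By uniqueness the extensions are compatible as $n$ varies. They define a series $\sum_j\theta_j\xi^j$ with $\theta_j\in\End_K(V)$.

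By Lemma \ref{V} c), the map $\theta_0:V\to V(\psi)$ is an isomorphism. After composing with its inverse we have $\theta_0=1$ and $\psi=1$, and equivariance becomes \eqref{eq:theta}. Finally take $0\neq u\in\Uh$. Both $u$ and $\theta u$ lie in the algebraic tensor product $\Oh\otimes_KV$, which gives b).
\end{proof}

The operator $\nabla=\theta_1$ is the connection of the title. Equation \eqref{eq:theta} gives
\begin{equation}\label{eq:nabla}
\gamma^{-1}\nabla\gamma=\lambda(\gamma)\nabla-\beta(\gamma)\;.
\end{equation}
If $\nabla$ had an eigenvector, $\Gamma$ would permute infinitely many of its eigenspaces. Property b) yields a substitute for this.

\begin{prop}\label{induced}
In the situation of Proposition \ref{theta}, there are a subgroup $H\subset\Gamma$ of infinite index and a non-zero $kH$-submodule $L\subset V$ such that the sum $\sum_{\gamma\in\Gamma/H}\gamma L$ is direct.
\end{prop}

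\begin{proof}
For $j\in\Z$ put
\[
S_j=\{\delta\in\End_K(V)\mid\gamma^{-1}\delta\gamma=\lambda(\gamma)^j\delta\ \text{ for all }\gamma\in\Gamma\}\;.
\]
We have $S_0=K$ by \eqref{eq:schur}, and the non-zero elements of $S_j$ are invertible by Lemma \ref{V} c). Hence $S=\bigoplus_jS_j$ is either $K$ or a Laurent polynomial ring $K[w^{\pm1}]$, with $w\in S_e$ for some $e\geq1$.

By \eqref{eq:nabla} the derivation $\partial=[\nabla,-]$ maps $S_j$ to $S_{j+1}$. So either $\partial$ vanishes on $S$, or $e=1$ and $\partial=\kappa w^2\,d/dw$ with $\kappa\in K$. Thus $V$ is a module over the Ore extension $\Dh=S[\nabla;\partial]$, which is a Noetherian domain. The series $\exp(\xi\nabla)$ also satisfies \eqref{eq:theta}. It follows that
\[
\theta(\xi)=\exp(\xi\nabla)\,\delta(\xi)\;,\qquad\delta(\xi)=1+\sum_{j\geq1}\delta_j\xi^j\ \text{ with }\delta_j\in S_j\;.
\]

We claim that $V$ has non-zero $\Dh$-torsion. Otherwise the finitely generated module $\Dh W$ embeds into a free module. Then there is a $\Dh$-linear map $\pi:\Dh W\to\Dh$ with $\pi(u)\neq0$. In $\Dh[[\xi]]$ we obtain
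\[
\exp(\xi\nabla)\,x=y\;,\qquad x=\delta(\xi)\pi(u)\neq0\;,\quad y=\pi(\theta u)\;.
\]
Since $W$ is finite dimensional, the coefficients $x_i$ and $y_i$ have bounded degree in $\nabla$. Let $d=\max_i(\deg x_i-i)$, and let $s_i\in S$ be the coefficient of $\nabla^{d+i}$ in $x_i$. Only finitely many $s_i$ are non-zero, and at least one is. For large $n$ the coefficient of $\nabla^{d+n}$ in $n!\,y_n$ equals
\[
\sum_is_i\,n(n-1)\cdots(n-i+1)\;.
\]
This is a non-zero polynomial in $n$, which contradicts the boundedness of $\deg y_n$. The claim follows.

Suppose first that $V$ has non-zero $S$-torsion. Then $S=K[w^{\pm1}]$, and for some maximal ideal $\mathfrak m$ the space $L$ of vectors killed by $\mathfrak m$ is non-zero. The group $\Gamma$ permutes these spaces for the various maximal ideals, and their sum is direct. The stabilizer $H$ of $\mathfrak m$ has infinite index because $\lambda$ has infinite order.

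Now suppose that $V$ is $S$-torsion-free. Let $\widetilde S$ be the quotient field of $S$. The actions of $\nabla$ and $\Gamma$ extend to $\widetilde V=\widetilde S\otimes_SV\supset V$. By the claim, $\widetilde V$ has a simple $\widetilde S[\nabla;\partial]$-submodule $T$ of finite dimension over $\widetilde S$. Let $\widetilde L$ be the sum of all submodules isomorphic to $T$. The group $\Gamma$ permutes the isotypic components of the socle of $\widetilde V$. Let $H$ be the stabilizer of $\widetilde L$ and put $L=\widetilde L\cap V\neq0$. It remains to see that $H$ has infinite index.

The trace of the matrix of $\nabla$ in a basis of $T$ is an isomorphism invariant modulo the elements $\partial h/h$ with $h\in\widetilde S^\times$. These elements are zero or vanish at $w=0$, so no non-zero constant is among them. An element $f\in F$ commutes with $\widetilde S$. By \eqref{eq:nabla} the traces for $T$ and $fT$ differ by the constant $\beta(f)\dim T$. Hence $H\cap F$ lies in the kernel of the non-zero homomorphism $\beta:F\to k$, and this kernel has infinite index in $F$.
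\end{proof}

We can now prove the vanishing theorem.

\begin{theorem}\label{vanish}
Let $\Gamma$ be polycyclic-by-finite and let $E$ be a mixing injective $\Q\Gamma$-module. Then $J_\Gamma(E)=0$.
\end{theorem}

\begin{proof}
The $k\Gamma$-module $\Hom_\Q(k,E)$ is injective. As a $\Gamma$-module it is a product of copies of $E$, so it is mixing and contains $E$. We may therefore assume that $E$ is an injective $k\Gamma$-module. Its restriction to any subgroup is again injective and mixing. By induction on the Hirsch length, $J_H(E)=0$ for all subgroups $H$ of infinite index.

By Lemma \ref{basic} b) we may assume that $\Gamma$ is neat. If $\Gamma=F$, the assertion follows from Theorems \ref{nil} and \ref{SW}. Otherwise $F$ has infinite index, so $J_F(E)=0$. Since $k\Gamma$ is Noetherian, $E$ is a direct sum of indecomposable injectives, and we may assume that it is indecomposable.

If $J_\Gamma(E)\neq0$, then Propositions \ref{theta} and \ref{induced} give a non-zero submodule $\Ind_H^\Gamma L\subset E$, where $H$ has infinite index. We have $J_H(L)\subset J_H(E)=0$, hence $J_\Gamma(\Ind_H^\Gamma L)=0$ by Lemma \ref{basic} c). As $E$ is uniform, Theorem \ref{ess} gives $J_\Gamma(E)=0$, a contradiction.
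\end{proof}

\section{Algebraic dynamical systems}\label{sec:dyn}
Under Pontrjagin duality, algebraic factors of $X$ correspond to submodules of $M=X^*$, and closed invariant subgroups correspond to quotients. The group $X$ is connected if and only if $M$ has no $\Z$-torsion. In this case the injective hull $E(M)$ over $\Z\Gamma$ is also the injective hull of $\Q\otimes M$ over $\Q\Gamma$. The dual of $\T^{\Gamma/C}$ is the permutation module $\Z[\Gamma/C]$.

\begin{theorem}\label{main}
Let a polycyclic-by-finite group $\Gamma$ act by automorphisms on a compact connected metrizable abelian group $X$, and put $M=X^*$. The following assertions are equivalent:\\
a) The action is mixing of all orders.\\
b) No element of infinite order in $\Gamma$ fixes a non-zero vector of $E(M)$.\\
c) There is no infinite cyclic subgroup $C\subset\Gamma$ such that $X$ has a non-trivial algebraic factor in common with a closed invariant subgroup of $\T^{\Gamma/C}$.
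\end{theorem}

\begin{proof}
Every infinite subgroup of $\Gamma$ has an element of infinite order, so b) says that $E(M)$ is mixing. By Proposition \ref{dict}, assertion a) means that $J_\Gamma(M)=0$, or equivalently $J_\Gamma(\Q\otimes M)=0$. Thus a) implies b) by Theorem \ref{ess} and Lemma \ref{basic} d), and b) implies a) by Theorem \ref{vanish}.

Assertion c) says that no non-zero submodule of $M$ embeds into a quotient of any $\Z[\Gamma/C]$. If $C$ fixes $0\neq v\in E(M)$, then $M\cap\Z\Gamma v$ is such a submodule. Conversely, let $0\neq M'\subset M$ embed into a quotient $Q$ of $\Z[\Gamma/C]$. The inclusion $M'\to E(M)$ extends to $Q$. The image of the generator of $Q$ is then a non-zero vector fixed by $C$.
\end{proof}

Combining Proposition \ref{dict} with Theorems \ref{nil} and \ref{SW} we obtain:

\begin{theorem}\label{mainnil}
Let $\Gamma$ be finitely generated and virtually nilpotent.\\
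a) An algebraic action of $\Gamma$ is mixing of all orders if and only if its restriction to every abelian subgroup is mixing of all orders.\\
b) Every mixing algebraic action of $\Gamma$ on a connected group is mixing of all orders.
\end{theorem}

Neither assertion holds for polycyclic groups in general.

\begin{prop}\label{counter}
Let $H=A\rtimes\langle t\rangle$, where $A=\Z^d$ with $d\geq1$ and no eigenvalue of $t$ on $A$ is a root of unity. Every polycyclic-by-finite group $\Gamma$ containing $H$ has a mixing algebraic action on a connected group which is not mixing of order four.
\end{prop}

\begin{proof}
The group $H$ acts on $A=H/\langle t\rangle$ by affine maps. Let $L\subset\Z[A]$ be the submodule of elements with coefficient sum zero. An element $h\neq1$ of $H$ has at most one periodic point in $A$, so it fixes no non-zero element of $L$. Hence $L$ is mixing. So is $M=\Ind_H^\Gamma L$, because a subgroup of finite index in the stabilizer of a vector fixes each of its components.

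Choose $0\neq a\in A$, and put $a_n=t^nat^{-n}$ and $m=[a]-[0]\in L$. The four edges of the parallelogram with vertices $0,a,a+a_n,a_n$ give the relation
\[
m+(at^n)m-a_nm-t^nm=0\;.
\]
The elements $a_n$ for $n\in\Z$ are pairwise distinct. Hence $\gamma^{-1}\gamma'\to\infty$ for any two of the four sequences $1$, $at^n$, $a_n$, $t^n$. By the proof of Proposition \ref{dict}, the action on $M^*$ is not mixing of order four.
\end{proof}

\begin{cor}
A polycyclic-by-finite group is virtually nilpotent if and only if assertion b) of Theorem \ref{mainnil} holds for all its quotients.
\end{cor}

\begin{proof}
One direction is Theorem \ref{mainnil}. If $\Gamma$ is not virtually nilpotent, let $F$ be the Fitting subgroup of a neat normal subgroup of finite index. By Step 2 in the proof of Proposition \ref{theta}, some $t\in\Gamma$ has an eigenvalue on $F^{\ab}\otimes\Q$ which is not a root of unity. Let $F'$ be the kernel of $F\to F^{\ab}\otimes\Q$. Let $A\subset F/F'$ be the subgroup killed by the minimal polynomial of this eigenvalue. Then Proposition \ref{counter} applies to $A\rtimes\langle t\rangle\subset\Gamma/F'$.
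\end{proof}

\begin{rem}
We have no criterion for disconnected $X$ when $\Gamma$ is not virtually nilpotent. Both \S\,\ref{sec:ess} and \S\,\ref{sec:conn} use characteristic zero.
\end{rem}

\section{Principal actions and $p$-adic expansiveness}\label{sec:princ}
For $f\in M_r(\Z\Gamma)$ put $M_f=(\Z\Gamma)^r/(\Z\Gamma)^rf$ and $X_f=M_f^*$. If $f$ becomes invertible over a ring $\Lambda\supset\Z\Gamma$, then $m\mapsto mf^{-1}$ embeds $M_f$ into $(\Lambda/\Z\Gamma)^r$. This makes our criteria easy to check in some cases.

\begin{lemma}\label{novikov}
Let $\Gamma=N\rtimes\langle t\rangle$ be poly-$\Z$ and let $R$ be $\Z$ or a field. Suppose that the highest or the lowest coefficient of $f=\sum_jf_jt^j\in R\Gamma$ is a unit of $RN$. Then $R\Gamma/R\Gamma f$ is torsion-free over $RN$.
\end{lemma}

\begin{proof}
The element $f$ is invertible in the ring $\Lambda$ of skew Laurent series over $RN$ in $t$ or in $t^{-1}$. Since $RN$ is a domain, $\Lambda/R\Gamma$ is torsion-free over $RN$.
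\end{proof}

\begin{example}
Let $\Gamma=\langle x,y\rangle$ be the Heisenberg group and put $M=\F_2\Gamma/\F_2\Gamma(1+x+y)$. Its dual is the subshift
\[
X=\{(s_\gamma)\in\F_2^\Gamma\mid s_\gamma+s_{\gamma x}+s_{\gamma y}=0\ \text{ for all }\gamma\}\;.
\]
It has entropy zero, since the rule determines each coset of $\langle x,[x,y]\rangle$ from the preceding one.

Every abelian subgroup of $\Gamma$ lies in the kernel $N$ of a surjection $\Gamma\to\Z$. On the set $\{1,x,y\}$ this surjection attains its maximum or its minimum exactly once. By Lemma \ref{novikov}, every finitely generated $\F_2N$-submodule of $M$ embeds into a free module. So $J_N(M)=0$ by Lemma \ref{basic}, and $X$ is mixing of all orders by Theorem \ref{mainnil} a). For $\Gamma=\Z^N$ there is no non-trivial example of this kind, as a totally disconnected algebraic action which is mixing of all orders has completely positive entropy \cite[\S\,27]{Sch}.
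\end{example}

\begin{prop}\label{cyclic}
Let $\Gamma=A\rtimes\langle t\rangle$ with $A=\Z^d$ and $t$ of infinite order, and let $\Q(A)$ be the quotient field of $\Z A$. Let $M$ be a countable $\Z\Gamma$-module which is torsion-free over $\Z A$. Then the action on $M^*$ is mixing of all orders if and only if $\widetilde M=\Q(A)\otimes_{\Z A}M$ is mixing.
\end{prop}

\begin{proof}
The module $E(M)$ is torsion-free and divisible over $\Z A$. Hence it is a $\Q(A)$-vector space containing $\widetilde M$. By Theorem \ref{main} it suffices to show that $\widetilde M$ is not mixing if some $\gamma\neq1$ fixes a vector $0\neq v\in E(M)$. Such a $\gamma$ lies in $At^j$ with $j\neq0$. The lines $\Q(A)t^iv$ are stable under $A\langle t^j\rangle$. Their sum is $\Gamma$-stable, so it meets $\widetilde M$. It is also semisimple over the crossed product of $\Q(A)$ by $\langle t^j\rangle$. Thus $\widetilde M$ contains a copy of one of these lines, and hence a non-zero vector fixed by some $t^i\gamma t^{-i}$.
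\end{proof}

\begin{example}
For $\Gamma$ as in the proposition let $f=t-1-x$ with $1\neq x\in A$. By Lemma \ref{novikov} the proposition applies to $M_f$. The space $\widetilde M_f$ is spanned by a vector $m$ with $tm=(1+x)m$. Let $\sigma$ be conjugation by $t$. If $hm\neq0$ is fixed by $at^j$ with $j>0$, then
\[
h/\sigma^j(h)=a\prod_{i=0}^{j-1}\sigma^i(1+x)\;.
\]
Counting irreducible factors in $\Q A$ with multiplicities gives zero on the left and a positive number on the right. Hence $X_f$ is mixing of all orders.
\end{example}

Finally let $c_0(\Gamma)$ be the algebra of series $\sum u_\gamma\gamma$ with $u_\gamma\in\Q_p$ tending to zero, equipped with the maximum norm. By \cite{D}, for residually finite $\Gamma$ the action on $X_f$ is $p$-adically expansive exactly if $f\in\GL_r(c_0(\Gamma))$.

\begin{lemma}\label{padic}
Let $\Gamma$ be poly-$\Z$ and let $0\neq a\in\Z\Gamma$ have coefficients in $\{0,\pm1\}$. If $u\in c_0(\Gamma)$ satisfies $au\in\Z\Gamma$, then $u\in\Z\Gamma$.
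\end{lemma}

\begin{proof}
This is clear for the trivial group. Otherwise write $\Gamma=N\rtimes\langle t\rangle$, $u=\sum u_jt^j$ and $a=\sum_{j\leq d}a_jt^j$ with $a_d\neq0$. The norm on $c_0(N)$ is multiplicative because $\F_pN$ is a domain.

Suppose that $u_j\neq0$ for arbitrarily large $j$. Given $j_0$, let $j$ be the largest index at which $\|u_j\|$ attains its maximum over $j>j_0$. The coefficient of $t^{d+j}$ in $au$ then has norm $\|u_j\|\neq0$. This is absurd for large $j_0$. By symmetry only finitely many $u_j$ are non-zero. Comparing highest coefficients and using induction on the Hirsch length, we see that the highest $u_j$ lies in $\Z N$. Subtract it and repeat.
\end{proof}

\begin{cor}
Let $\Gamma$ be polycyclic-by-finite and let $X_f$ be $p$-adically expansive. Then $X_f$ satisfies condition c) of Theorem \ref{main}. In particular it is mixing of all orders if it is connected.
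\end{cor}

\begin{proof}
Otherwise there are $m\in(\Z\Gamma)^r$ with non-zero class $\overline m\in M_f$ and $v\in\Z[\Gamma/C]$ such that the annihilator of $v$ kills $\overline m$. Let $\Gamma_0$ be a poly-$\Z$ subgroup of finite index, and let $\Phi$ run through a right F\o lner sequence in $\Gamma_0$. The $2^{|\Phi|}$ partial sums of $\sum_{\gamma\in\Phi}\gamma v$ have $\ell^1$-norm $O(|\Phi|)$. Since $C$ is infinite, they are supported on a common set of $o(|\Phi|)$ cosets. There are only $\exp(o(|\Phi|))$ such vectors, so two of the sums agree for large $\Phi$.

Hence $a\overline m=0$ for some $0\neq a\in\Z\Gamma_0$ with coefficients in $\{0,\pm1\}$. This means that $a\,mf^{-1}\in(\Z\Gamma)^r$. Applying Lemma \ref{padic} on each coset of $\Gamma_0$, we get $mf^{-1}\in(\Z\Gamma)^r$. Thus $\overline m=0$, a contradiction.
\end{proof}

\begin{rem}
Lemma \ref{padic} also shows that every non-trivial algebraic factor of a $p$-adically expansive $X_f$ has positive entropy. The last assertion of the corollary can therefore also be deduced from \cite{CL} and \cite{RW}.
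\end{rem}

\begin{thebibliography}{Den18}

\bibitem[BB93]{BB}
C.~J.~B. Brookes and K.~A. Brown.
\newblock Injective modules, induction maps and endomorphism rings.
\newblock {\em Proc. London Math. Soc. (3)}, 67:127--158, 1993.

\bibitem[BG07]{BG}
Vitaly Bergelson and Alexander Gorodnik.
\newblock Ergodicity and mixing of non-commuting epimorphisms.
\newblock {\em Proc. London Math. Soc. (3)}, 95:329--359, 2007.

\bibitem[Bha03]{Bh}
Siddhartha Bhattacharya.
\newblock Higher order mixing and rigidity of algebraic actions on compact abelian groups.
\newblock {\em Israel J. Math.}, 137:211--221, 2003.

\bibitem[CL15]{CL}
Nhan-Phu Chung and Hanfeng Li.
\newblock Homoclinic groups, IE groups, and expansive algebraic actions.
\newblock {\em Invent. Math.}, 199:805--858, 2015.

\bibitem[Den18]{D}
Christopher Deninger.
\newblock $p$-adic limits of renormalized logarithmic Euler characteristics.
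\newblock arXiv:1801.02412, 2018.

\bibitem[Hal59]{H}
P.~Hall.
\newblock On the finiteness of certain soluble groups.
\newblock {\em Proc. London Math. Soc. (3)}, 9:595--622, 1959.

\bibitem[Led78]{Le}
Fran\c{c}ois Ledrappier.
\newblock Un champ markovien peut \^etre d'entropie nulle et m\'elangeant.
\newblock {\em C. R. Acad. Sci. Paris S\'er. A}, 287:561--563, 1978.

\bibitem[LS15]{LS}
Douglas Lind and Klaus Schmidt.
\newblock A survey of algebraic actions of the discrete Heisenberg group.
\newblock {\em Russian Math. Surveys}, 70:657--714, 2015.

\bibitem[Mas04]{Ma}
D.~W. Masser.
\newblock Mixing and linear equations over groups in positive characteristic.
\newblock {\em Israel J. Math.}, 142:189--204, 2004.

\bibitem[MR01]{MR}
J.~C. McConnell and J.~C. Robson.
\newblock {\em Noncommutative Noetherian rings}.
\newblock American Mathematical Society, Providence, RI, revised edition, 2001.

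\bibitem[Pas83]{P}
D.~S. Passman.
\newblock It's essentially Maschke's theorem.
\newblock {\em Rocky Mountain J. Math.}, 13:37--54, 1983.

\bibitem[Ros73]{R}
J.~E. Roseblade.
\newblock Group rings of polycyclic groups.
\newblock {\em J. Pure Appl. Algebra}, 3:307--328, 1973.

\bibitem[RW00]{RW}
Daniel~J. Rudolph and Benjamin Weiss.
\newblock Entropy and mixing for amenable group actions.
\newblock {\em Ann. of Math. (2)}, 151:1119--1150, 2000.

\bibitem[Sch95]{Sch}
Klaus Schmidt.
\newblock {\em Dynamical systems of algebraic origin}.
\newblock Birkh\"auser, Basel, 1995.

\bibitem[Seg83]{Se}
Daniel Segal.
\newblock {\em Polycyclic groups}.
\newblock Cambridge University Press, Cambridge, 1983.

\bibitem[SS19]{SS}
Reinhard Sch\"afke and Michael~F. Singer.
\newblock Consistent systems of linear differential and difference equations.
\newblock {\em J. Eur. Math. Soc.}, 21:2751--2792, 2019.

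\bibitem[SW93]{SW}
Klaus Schmidt and Tom Ward.
\newblock Mixing automorphisms of compact groups and a theorem of Schlickewei.
\newblock {\em Invent. Math.}, 111:69--76, 1993.

\end{thebibliography}
\end{document}
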